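\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Algebraic independence and difference equations for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ and $\psi$ be rational maps of degree at least $2$, with a common fixed point which is attracting or repelling for each of them. Let $f$ and $g$ be transcendental meromorphic germs at this point, satisfying linear difference equations over $\C(z)$ with respect to $\phi$ and $\psi$. We prove that $f$ and $g$ are algebraically independent over $\C(z)$, with two exceptions: the maps satisfy, in some order, a relation $\phi^a\circ\psi^b=\phi^c$, or the point is repelling and the maps commute. Every exceptional pair of maps does admit a common transcendental solution. At an attracting point we prove that the two algebras of solutions are linearly disjoint. This extends the conjectures of Loxton and van der Poorten, known for $z^p$ and $z^q$, to maps that need not commute.
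\end{abstract}

\keywords{Difference equations, rational maps, algebraic independence, harmonic measure}
\subjclass[2020]{12H10, 39B32, 37F10, 30D05}
\maketitle

\section{Introduction}

\subsection{Background, for commuting operators}

Let $K=\C(z)$ and let $\phi$ be a rational map fixing $0$. We write $\phi^n$ for its iterates. A \emph{linear $\phi$-difference equation} is an equation
\begin{equation}\label{eq:scalar}
a_0f+a_1\,f\circ\phi+\cdots+a_n\,f\circ\phi^n=0,\qquad a_i\in K,\quad a_0a_n\ne0.
\end{equation}
For $\phi(z)=z^q$ these are the Mahler equations. They are satisfied by the generating series of $q$-automatic sequences, and Cobham's theorem \cite{Co} on sequences automatic in two bases is a special case of the following result, conjectured by Loxton and van der Poorten.

\begin{thm}\label{thm:mahler}
Let $p,q\ge2$ be multiplicatively independent. If $f,g\in\C((z))\setminus K$ satisfy linear difference equations for $z^q$ and $z^p$ respectively, then they are algebraically independent over $K$.
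\end{thm}

Adamczewski and Bell \cite{Ad-Be} proved that $f\ne g$. Sch\"afke and Singer \cite{Sch-Si} gave a second proof, which also covers pairs of shifts and pairs of dilations. The full statement, in all three settings, is due to Adamczewski, Dreyfus, Hardouin and Wibmer \cite{A-D-H-W}. Recently Adamczewski and Faverjon \cite{Ad-Fa} obtained linear disjointness for Mahler functions in any number of independent bases.

De Shalit found that something new happens on an elliptic curve. Let $\mathcal K$ be the field of functions elliptic for some sublattice of a given lattice, and let $S=\mathcal K[z,z^{-1},\zeta(z)]$, where $\zeta$ is the Weierstrass zeta function.

\begin{thm}[\cite{dS2,dS3}]\label{thm:ell}
Let $p,q\ge2$ be coprime integers. The Laurent series which satisfy linear difference equations over $\mathcal K$ for both $z\mapsto qz$ and $z\mapsto pz$ form the ring $S$. A solution for $q$ and a solution for $p$, both outside $S$, are algebraically independent over $\mathcal K$.
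\end{thm}

Here two independent operators share transcendental solutions.

\subsection{Background, for arbitrary rational maps}

In all these theorems the two operators come from one algebraic group, and they commute. The proofs need this. It makes a common solution generate a finite dimensional module for both operators, and it lets one operator serve as a parameter in the Galois theory of the other. One non-commutative case, in which the operators generate a solvable group, is treated at the level of modules in \cite{dS-G}. The authors of \cite{A-D-H-W} ask, in the remarks following their main theorem, for the general principle behind such results.

Equations (\ref{eq:scalar}) for other maps occur in dynamics and in the enumeration of recursive structures; see Di Vizio, Fernandes and Mishna \cite{DV-F-M}. The results we know that compare two such maps concern particular functions: B\"ottcher functions of polynomials (Nguyen \cite{Ng}) and Poincar\'e functions (Pakovich \cite{Pa}). In this paper we compare arbitrary solutions, of equations of any order.

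\subsection{The main results}

Let $F$ be the field of germs of meromorphic functions at $0$, and $K^a$ the algebraic closure of $K$ in $F$. Let $S_\phi\subset F$ be the $K$-algebra of all solutions of equations (\ref{eq:scalar}). \emph{From now on $\phi$ and $\psi$ have degree at least $2$.} A fixed point with multiplier $0$ counts as attracting. We call $\phi$ and $\psi$ \emph{related} if, possibly after exchanging them,
\[
\phi^a\circ\psi^b=\phi^c\qquad\text{for some }a,b,c\ge1.
\]
Relations of this type are familiar from \cite{Le-Pr}. The maps $z^p$ and $z^q$ are related exactly when $p$ and $q$ are multiplicatively dependent.

\begin{thm}\label{thm:A}
Suppose that $\phi$ and $\psi$ fix $0$, with $|\phi'(0)|\ne1$ and $|\psi'(0)|\ne1$. The following are equivalent:

(i) There are $f\in S_\phi$ and $g\in S_\psi$, transcendental over $K$, which are algebraically dependent over $K$.

(ii) $S_\phi\cap S_\psi$ contains an element transcendental over $K$.

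(iii) Either $\phi$ and $\psi$ are related, or $0$ is repelling for both and $\phi\circ\psi=\psi\circ\phi$.
\end{thm}

By Ritt's theorem \cite{Ri2}, commuting maps with no common iterate are, up to conjugacy and sign, power maps, Chebyshev polynomials or Latt\`es maps. The operators of Theorem \ref{thm:ell} descend, through $\wp$, to such a Latt\`es pair. Theorem \ref{thm:A} therefore shows that the phenomenon found by de Shalit occurs only for elliptic curves and for the multiplicative group, where $\log z$ at $z=1$ is an example.

At an attracting point we prove more.

\begin{thm}\label{thm:B}
In the setting of Theorem \ref{thm:A}, assume that $0$ is attracting for $\phi$ and that $\phi$ and $\psi$ are not related. Then the algebras $K^aS_\phi$ and $K^aS_\psi$ are linearly disjoint over $K^a$.
\end{thm}

When $\phi'(0)=0$ every formal solution converges (section \ref{subsec:systems}), so Theorem \ref{thm:B} contains Theorem \ref{thm:mahler}, and gives a new proof of it. For an example outside the classical setting, the generating series of complete $\{2,3\}$-trees lies in $S_\phi$ for $\phi=z^2+z^3$, and the Green function of the Sierpi\'nski graph lies in $S_\psi$ for $\psi=z^2/(4-3z)$. Both are transcendental \cite{DV-F-M}. Related maps have multiplicatively dependent degrees, so these two series are algebraically independent. The theorem also applies to $z^2$ and $z(z-b)/(1-bz)$ for $0<b<1$, which have the same degree, the same basin and the same Julia set.

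Theorem \ref{thm:B} will follow from a statement in which the fixed points need not coincide. Consider a system
\begin{equation}\label{eq:system}
Y\circ\phi=AY,\qquad A\in GL_N(K).
\end{equation}
Call a solution \emph{free} if its coordinates satisfy no non-trivial linear relation whose coefficients are branches of algebraic functions.

\begin{thm}\label{thm:C}
Let $U$ and $U'$ be the immediate basins of attracting fixed points of $\phi$ and $\psi$. Let $Y$ and $Z$ be free solutions of a $\phi$-system and a $\psi$-system, meromorphic on $U$ and $U'$. Let $\Gamma\subset\PP^1\times\PP^1$ be an irreducible algebraic curve, neither horizontal nor vertical. If the products $Y_i(x)Z_j(y)$ are linearly dependent over the algebraic functions on a non-empty open subset of $\Gamma\cap(U\times U')$, then
\begin{equation}\label{eq:preper}
(\phi^{n+a},\psi^{m+b})(\Gamma)=(\phi^n,\psi^m)(\Gamma)\qquad\text{for some }n,m,a,b\ge1.
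\end{equation}
\end{thm}

\begin{rem*}
We do not treat indifferent fixed points, divergent series, or more than two maps. Nor do we describe the exceptional solutions for commuting maps, which is the subject of Theorem \ref{thm:ell}.
\end{rem*}

The proof of Theorem \ref{thm:C} uses no Galois theory. We magnify the given relation at a boundary point which is typical for harmonic measure. This produces a precompact family of relations along the curves $(\phi^n,\psi^m)(\Gamma)$. If two of these curves are very close but distinct, further magnification turns their difference into a small translation. A relation cannot survive such a translation, because the boundaries of the two basins no longer match. Hence the curves repeat.

Forming the family $\psi^m\circ\phi^{-n}$ and proving it finite is the strategy used for symmetries of Julia sets by Levin \cite{Le}, and later in \cite{D-F-G,Ji-Xie}; joinings of rational maps are studied in \cite{Bi-He}. Finiteness there comes from the geometry of the Julia set or of its measure, and fails for Lebesgue measure on a circle. Here it comes from the solutions. Letting nearby orbits drift apart is an idea from measure rigidity, as is the normal form of section \ref{subsec:normal} (compare \cite{Ka-Sa} and \cite[Appendix D]{B-E-F-RH}).

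\subsection{Outline of the paper}

Section 2 collects the facts we need on systems, analytic continuation and harmonic measure. Section 3 contains preliminary results on Poincar\'e functions. Section 4 studies a system near the boundary of a basin. In Section 5 we first deduce Theorems \ref{thm:B} and \ref{thm:A}, and then prove Theorem \ref{thm:C}. For basic complex dynamics we refer to \cite{Mi}.

\section{Review of difference systems and harmonic measure}

\subsection{Difference systems}\label{subsec:systems}

As usual, $S_\phi$ is the set of coordinates of the solutions $Y\in F^N$ of the systems (\ref{eq:system}). Iterating (\ref{eq:system}) gives $Y\circ\phi^n=A_nY$ with $A_n\in GL_N(K)$. If the fixed point is attracting, this continues $Y$ meromorphically to the immediate basin.

If the fixed point is repelling, with multiplier $\lambda$, let $P$ be the \emph{Poincar\'e function}. It is meromorphic on $\C$, sends $0$ to the fixed point, and satisfies $P'(0)=1$ and $P(\lambda s)=\phi(P(s))$. Comparing degrees shows that $P$ is transcendental. Equation (\ref{eq:system}) continues $Y\circ P$ meromorphically to $\C$.

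Suppose that $\phi(0)=\phi'(0)=0$. For large $k$, the operator $y\mapsto A^{-1}(y\circ\phi)$ is a contraction on the vectors $y$ such that $z^{-k}y$ is holomorphic and bounded in a small disc. It also raises the order of formal vectors divisible by $z^k$. Applied to the tail of a formal solution, this shows that the solution converges.

\begin{lem}\label{lem:free}
Let $0$ be attracting for $\phi$, and let $Y\in F^N$ solve (\ref{eq:system}). There are rational maps $\phi_1$ and $\varpi$ fixing $0$, with $\varpi'(0)\ne0$ and $\varpi\circ\phi_1=\phi\circ\varpi$, and a free solution $Y^1$ of a $\phi_1$-system, such that the coordinates of $Y^1\circ\varpi^{-1}$ form a basis of the $K^a$-span of the coordinates of $Y$.
\end{lem}

\begin{proof}
The algebraic closure $K_1$ of $K$ in $K(Y)$ is finite over $K$ and stable under $\phi$. It is the function field of a curve $\varpi:C\to\PP^1$, to which $\phi$ lifts as a map $\phi_1$ of the same degree. The inclusion $K_1\subset F$ defines a point of $C$ at which $\varpi$ is unramified, and this point is an attracting fixed point of $\phi_1$. A curve of positive genus has no self-map of degree $\ge2$ with such a point, so $C=\PP^1$.

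The $K_1$-span of the coordinates of $Y$ is also spanned by those of $Y\circ\phi$. A basis $Y^1$ of it therefore solves an invertible $\phi_1$-system. It is free because $K(Y)/K_1$ is a regular extension.
\end{proof}

\subsection{The Riemann surface of a germ}

Let $v$ be a germ of a holomorphic map from $\PP^1$ to a projective manifold $M$. Among the irreducible germs of analytic curves in $\PP^1\times M$, those which are continuations of the graph of $v$ form a connected Riemann surface $X(v)$. It carries the two maps $z$ and $v$. A holomorphic map from a connected Riemann surface to $\PP^1\times M$ which parametrizes an open piece of the graph factors uniquely through $X(v)$. If $X(v)$ is compact then $v$ is algebraic.

We shall use repeatedly that a non-compact Riemann surface which receives a non-constant map from $\C$ is $\C$ or $\C^\times$.

\subsection{Harmonic measure}\label{subsec:harmonic}

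Let $U$ be the immediate basin of an attracting fixed point of $\phi$. In this subsection, in Section 4 and in the proof of Theorem \ref{thm:C}, we choose the coordinate so that this point is $\infty$. Then $\partial U$ is a compact subset of $\C$, contained in the Julia set $J$. A \emph{rational disc} is a disc whose centre has rational coordinates and whose radius is rational.

An \emph{access} $e$ consists of a point $x\in\partial U$ and, for every open set $O\ni x$, a component $e(O)$ of $O\cap U$, compatibly with inclusions. An access is determined by $x$ and its values on rational discs, so the accesses form a standard Borel space. The map $\phi$ acts on this space. A path in $U$ converging to a point of $\partial U$ defines an access. Since $J$ is not polar, Brownian motion started at $z\in U$ leaves $U$ almost surely. Let $\omega_z$ be the law of the resulting access, and let $\omega=\omega_\infty$.

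\begin{lem}\label{lem:harm}
(i) The measures $\omega_z$ are equivalent, and $\omega$ is invariant and ergodic.

(ii) The law of $x$ has no atoms, and $\log|R(x)|$ is $\omega$-integrable for every $R\in K^\times$.

(iii) $\chi=\int\log|\phi'(x)|\,d\omega$ is positive.

(iv) If $O$ is a connected open set meeting $\partial U$ and $\Omega$ is a component of $O\cap U$, then the accesses with $x\in O$ and $e(O)=\Omega$ form a set of positive measure.
\end{lem}

\begin{proof}
For a Borel set $E$, the function $u_E(z)=\omega_z(E)$ is harmonic, which gives the equivalence. By conformal invariance of Brownian motion, $u_{\phi^{-1}E}=u_E\circ\phi$, so $\omega$ is invariant. Suppose that $E=\phi^{-n}E_n$ almost everywhere, for every $n$. Then $u_E=u_{E_n}\circ\phi^n$. The $u_{E_n}$ are equicontinuous and $\phi^n\to\infty$, so $u_E$ is constant. By L\'evy's zero-one law it is $0$ or $1$. Thus $\omega$ is exact, and in particular ergodic.

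The law of $x$ is the equilibrium measure of $\PP^1\setminus U$. Its logarithmic potential is finite everywhere in $\C$ by Frostman's theorem, which gives (ii). It is exact and non-atomic, so it has positive entropy $h$. Ruelle's inequality $h\le2\max(\chi,0)$ gives (iii); see \cite{Pr-Ur} for these facts.

Some iterate of $\phi$ maps $O\cap J$ onto $J$, so $O\cap J$ is not polar. With positive probability, Brownian motion started in $\Omega$ therefore leaves $\Omega$ before it leaves $O$. This gives (iv).
\end{proof}

\section{Some preliminary results}

In this section $P$ is the Poincar\'e function of $\phi$ at a repelling fixed point with multiplier $\lambda$, and $P_n(s)=P(\lambda^{-n}s)$. Thus $P=\phi^n\circ P_n$, and $P_n$ is injective on a disc $|s|<\varepsilon|\lambda|^n$, with $\varepsilon$ independent of $n$.

\subsection{Symmetries at infinity}

Put $s=e^\ell$. Let $\mathcal G$ be the group of germs, on right half-planes, of the maps
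\[
\tau(\ell)=\ell+b+\epsilon(e^{-\ell/N}),
\]
where $N\ge1$ and $\epsilon$ is a convergent series without constant term. If $b=0$ we call $\tau$ \emph{parabolic}. If moreover $\tau\ne\mathrm{id}$, then $\tau(\ell)-\ell\sim ce^{-\eta\ell}$ for some $c\ne0$ and $\eta>0$, and we call $\eta$ the \emph{order} of $\tau$. We use the standard formal theory of such germs \cite[\S6]{Il-Ya}:
\begin{itemize}
\item The commutator of germs of orders $\eta\ne\eta'$ has order $\eta+\eta'$. That of two germs of order $\eta$ is trivial or has larger order.
\item A parabolic germ is the time-one map of a unique formal vector field, its generator. Commuting non-trivial parabolic germs have proportional generators.
\end{itemize}
Let $\mathcal G_P$ be the subgroup of those $\tau$ for which $P\circ\tau$ is algebraic over $\C(P)$, where $P$ is viewed as a function of $\ell$. It contains $L(\ell)=\ell+\log\lambda$.

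\begin{lem}\label{lem:sym}
Suppose that $\mathcal G_P$ contains a parabolic $\tau\ne\mathrm{id}$, of order $\eta$. Then the generator of $\tau$ is a constant multiple of $s^{1-\eta}\partial_s$, and every element of $\mathcal G_P$ is affine in the variable $s^\eta$.
\end{lem}

\begin{proof}
We first show that $\eta\le1$. Otherwise $\tau$ moves $s$ by $o(1)$ as $s\to\infty$. The iterated preimages of $P(0)$ accumulate at $P(0)$, so there is $b\ne0$ with $P(b)=P(0)$. Write $P(b+x)=P(\kappa(x))$, where $\kappa(x)=cx^k+\cdots$ and $c\ne0$. Put $s_n(t)=\lambda^n(b+\lambda^{-n/k}t)$. For fixed $j$,
\[
P_j(s_n(t))=P\big(\lambda^{n-j}\kappa(\lambda^{-n/k}t)\big)\longrightarrow P_j(ct^k)
\]
locally uniformly. The limit is unchanged if $s_n(t)$ is moved by $o(1)$. Now $P_j$ is algebraic over $\C(P)$, so $(P_j,P_j\circ\tau)$ takes values in an irreducible algebraic curve. By the limit just computed, this curve is the diagonal. Hence $P_j\circ\tau=P_j$ for all $j$, and letting $j\to\infty$ gives $\tau=\mathrm{id}$, a contradiction.

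So the orders which occur in $\mathcal G_P$ are bounded. By the first fact above they are all equal, and the parabolic elements of $\mathcal G_P$ commute. By the second, every element of $\mathcal G_P$ multiplies the generator of $\tau$ by a constant. For $L$ this forces the generator to be a monomial, since $|\lambda|\ne1$. It is then a multiple of $\partial/\partial(s^\eta)$, and the last assertion follows.
\end{proof}

\subsection{A factorization theorem}

We use a theorem of Ritt \cite{Ri1}: a non-constant periodic meromorphic function $\Theta$ on $\C$ which satisfies $\Theta(mw)=\phi(\Theta(w))$, with $|m|>1$, is either elliptic or a rational function of an exponential. In the elliptic case $\phi$ is a Latt\`es map, and has no attracting cycle.

\begin{prop}\label{prop:factor}
Suppose that $P=R\circ h$, where $h:\C\to X_0$ is holomorphic, $X_0$ is $\C$ or $\C^\times$, and $R$ is meromorphic and transcendental on $X_0$. Then one of the following holds:

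(a) $X_0=\C$ and $h$ is a polynomial.

(b) For some $k\in\{1,2\}$ and $c\ne0$, the function $P(w^k)$ is elliptic and $h(w^k)$ is a rational function of $e^{cw}$. In particular $\phi$ is a Latt\`es map.
\end{prop}

\begin{proof}
Let $X_n$ be the normalization of the irreducible component of
\[
\{(x,y)\in X_0\times\PP^1\mid R(x)=\phi^n(y)\}
\]
which contains the image of $(h,P_n)$. It comes with a proper map $p_n:X_n\to X_0$ of finite degree $N_n$, a function $R_n=y$, and a map $h_n:\C\to X_n$, such that $h=p_n\circ h_n$ and $P_n=R_n\circ h_n$. So $X_n$ is $\C$ or $\C^\times$, and $p_n$ is rational. The surfaces form a tower $X_{n+1}\to X_n$, and $h_n$ is injective on $|s|<\varepsilon|\lambda|^n$. If $N_n$ is bounded then $h$ has bounded valence, and (a) holds.

Assume that $N_n\to\infty$. Write $h_n=h_n(0)+h_n'(0)k_n$. By Koebe's theorem $k_n(s)\to s$ locally uniformly. There are two cases.

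\emph{Some $X_{n_0}$ is $\C^\times$.} Then so is every later $X_n$, and in suitable coordinates $h_{n_0}=h_n^N$ with $N=N_n/N_{n_0}$. The function $k_n'h_{n_0}/h_{n_0}'-k_n/N$ is constant. Letting $n\to\infty$ shows that $h_{n_0}$ is an exponential. Hence $h$ is a rational function of $e^{cs}$.

\emph{All the $X_n$ are $\C$.} Fix a large $n$ and put $N=N_n$. Let $W\to X_0$ be the Galois closure of the polynomial $p_n$, and $G$ its group. Composing $R_n$ with the $N$ lifts $W\to X_n$ gives distinct functions $y_1,\dots,y_N$ on $W$, all satisfying $\phi^n(y_i)=R$. They generate the function field of a compact curve $C$, on which $G$ acts faithfully. The map $W\to C$ has an essential singularity at a puncture, because $R$ has one. By Picard's theorem $C$ has genus $0$ or $1$.

The monodromy at infinity is an $N$-cycle in $G$, and $N>6$. In genus $0$ the group $G$ is therefore cyclic or dihedral; let $G_0$ be the cyclic subgroup of rotations. In genus $1$ let $G_0$ be the subgroup of translations. In both cases $G_0$ is abelian, normal, and contains the $N$-cycle, so it acts simply transitively on the $y_i$. An element outside $G_0$ commutes with at most $4$ elements of $G_0$. It follows that every non-trivial element of $G$ fixes at most $4$ of the $y_i$, and that an element of order $k$ has at most $N/k+4$ cycles. If $k_1,k_2,\dots$ are the orders of the monodromies at the finite critical values, the Riemann--Hurwitz formula gives
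\[
N-1\ge\sum_i\big(N(1-1/k_i)-4\big).
\]
For $N>42$ there is either one finite critical value, or there are two and $k_1=k_2=2$.

The set of critical values increases with $n$, so it stabilizes, and we may take it to be $\{0\}$ or $\{\pm1\}$. In the first case $h=h_n^N$ in a suitable coordinate, and $h$ is an exponential as before. In the second, $p_n^2-1$ has $N-1$ double roots and two simple ones. Placing the latter at $\pm1$ gives $(1-x^2)p_n'^2=N^2(1-p_n^2)$. Therefore
\[
k_n'^2\,\frac{1-h^2}{h'^2}+\frac{k_n^2}{N^2}=\alpha_n+\beta_nk_n
\]
with constants $\alpha_n,\beta_n$. In the limit $(1-h^2)/h'^2=\alpha+\beta s$. So $h=\sin v$, where $dv=ds/\sqrt{\alpha+\beta s}$. If $\beta\ne0$, the substitution $v\mapsto v+2\pi$ is a parabolic element of $\mathcal G_P$, with generator $2\pi\sqrt{\alpha+\beta s}\,\partial_s$. Lemma \ref{lem:sym} then gives $\alpha=0$.

In all cases $h(w^k)$ is a rational function of some $e^{cw}$, with $k\in\{1,2\}$. Ritt's theorem applies to $\Theta(w)=P(w^k)$. If $\Theta$ were a rational function of an exponential, the two exponentials would have commensurable periods, and $R$ would be algebraic. So $\Theta$ is elliptic.
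\end{proof}

\subsection{Invariant germs}

Let $v$ be a germ, at the repelling fixed point, of a holomorphic map to $\PP^{N-1}$. Suppose that $v\circ\phi=Av$ with $A\in GL_N(K)$. The map $(z,v)\mapsto(\phi(z),A(z)v)$ induces a holomorphic self-map $\Phi$ of $X=X(v)$. The pair $(P,v\circ P)$ extends to $\C$ and induces $h:\C\to X$, with $P=z\circ h$ and $h(\lambda s)=\Phi(h(s))$.

\begin{cor}\label{cor:germ}
If $v$ is not algebraic, then $X$ is $\C$ or $\C^\times$ and $z$ is a transcendental function on $X$. If moreover $\phi$ is not a Latt\`es map, then $\Phi$ is injective.
\end{cor}

\begin{proof}
Since $X$ is not compact, it is $\C$ or $\C^\times$. Suppose that $z$ is rational on $X$. From $z\circ\Phi=\phi\circ z$ we see that $\Phi$ is rational of degree $d=\deg\phi$. The set of punctures is completely invariant, so near each puncture $\Phi^2$ is conjugate to $x\mapsto x^D$, with $D=d^2$.

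Lift $v$ to a holomorphic vector without zeros on a punctured disc. Then $v(x^D)=u(x)B(x)v(x)$, where the matrix $B$ is meromorphic at $0$ and the scalar $u$ has no zeros or poles in a smaller punctured disc. Let $m(t)$ be the mean of $\log\|v\|$ over $|x|=e^{-t}$. The mean of $\log|u|$ is affine in $t$, so $m(Dt)\le m(t)+O(t)$, and hence $m(t)\le Ct$ for large $t$. By Jensen's formula, a linear form in $v$ either vanishes identically or has finitely many zeros near $0$. By Picard's theorem $v$ extends to the puncture. So $v$ is algebraic, contrary to assumption.

Thus $z$ is transcendental. If $\phi$ is not Latt\`es, Proposition \ref{prop:factor} shows that $h$ is a polynomial. Then $h(\lambda s)=\Phi(h(s))$ forces $\Phi$ to have degree $1$.
\end{proof}

\section{Difference systems near the boundary of a basin}

We keep the notation of section \ref{subsec:harmonic}, and fix a free solution $Y$ of (\ref{eq:system}) on $U$. Let $(\Xi,T,\widehat\omega)$ be the natural extension of $\phi$ acting on accesses. It is invertible and ergodic. A point $\xi\in\Xi$ lies over an access $e_\xi$ at a point $x_\xi$. We write $\D$ for the unit disc.

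\subsection{A normal form}\label{subsec:normal}

A positive function $b$ on $\Xi$ is \emph{tempered} if $\log b(T^n\xi)=o(|n|)$ almost everywhere. This holds when $\log b$ is integrable. We use two facts from \cite[\S S.2]{Ka-Ha}.
\begin{itemize}
\item (Oseledets--Pesin reduction.) Let $M:\Xi\to GL_N(\C)$ have $\log\|M^{\pm1}\|$ integrable, and let $\chi_i$ be its Lyapunov exponents. For every $\varepsilon>0$ there is a measurable $L_\xi$, with $\|L_\xi^{\pm1}\|$ tempered, such that $L_{T\xi}^{-1}M(\xi)L_\xi$ is block diagonal and the singular values of its $i$th block lie in $[e^{\chi_i-\varepsilon},e^{\chi_i+\varepsilon}]$.
\item Below any tempered function there is a positive measurable $\delta$ with $|\log\delta(T\xi)-\log\delta(\xi)|\le\varepsilon$.
\end{itemize}

\begin{prop}\label{prop:normal}
After restricting $\Xi$ to an invariant Borel set of full measure, there are constants $\theta<1<C_0$ and $k_0$, and the following data, depending on $\xi$ in a Borel way.

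(i) A number $\rho(\xi)$ with $C_0^{-1}\le|\rho(\xi)|\le\theta$, and a univalent map $\pi_\xi:\D\to\C$ with $\pi_\xi(0)=x_\xi$ and $|\pi_\xi-x_\xi|\le C_0$, such that
\[
\phi(\pi_\xi(\rho(\xi)t))=\pi_{T\xi}(t).
\]

(ii) A holomorphic map $H_\xi:\D\to GL_N(\C)$ with the following property. Put $Y_\xi=H_\xi^{-1}(Y\circ\pi_\xi)$ and $r_n(\xi)=\rho(\xi)\cdots\rho(T^{n-1}\xi)$. Then
\begin{equation}\label{eq:Q}
Y_{T^n\xi}(t)=Q_{\xi,n}(t)\,Y_\xi(r_n(\xi)t)
\end{equation}
for $t\in\D$ with $\pi_\xi(r_n(\xi)t)\in U$, where $Q_{\xi,n}$ and $Q_{\xi,n}^{-1}$ are polynomial matrices of degree at most $k_0$, bounded by $C_0^n$ on $\D$.
\end{prop}

\begin{proof}
(i) Apply the two facts to $\phi'(x_\xi)$, using Lemma \ref{lem:harm}. We obtain a radius $b(\xi)\le1$, smaller than any prescribed tempered function, such that
\[
\rho(\xi)=\frac{b(T\xi)}{b(\xi)\phi'(x_\xi)}\quad\text{satisfies}\quad e^{-\chi-2\varepsilon}\le|\rho(\xi)|\le e^{-\chi+2\varepsilon}.
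\]
Use the charts $t\mapsto x_\xi+b(\xi)t$. The distance from $x_\xi$ to the critical values is tempered. So we may arrange that the inverse branch $g_\xi(t)=\rho(\xi)t+\cdots$ of $\phi$, from the chart at $T\xi$ to the chart at $\xi$, is univalent on a disc of a fixed large radius $R_0$. By Koebe's theorem $g_\xi(t)=\rho(\xi)t(1+O(|t|/R_0))$ for $|t|<8$. Hence
\[
\kappa_\xi=\lim_{n\to\infty} r_n(T^{-n}\xi)^{-1}\,g_{T^{-n}\xi}\circ\cdots\circ g_{T^{-1}\xi}
\]
exists and is univalent on $8\D$, with $\kappa_\xi'(0)=1$ and $\kappa_\xi\circ g_\xi=\rho(\xi)\kappa_{T\xi}$. Its image contains $2\D$. Put $\pi_\xi=x_\xi+b(\xi)\kappa_\xi^{-1}$ on $2\D$.

(ii) Apply the reduction to $A(x_\xi)$, and let $D_\xi$ be the resulting block diagonal matrix. Let $\mathcal B$ be the Banach algebra of matrix power series in $t$, normed by the sum of the norms of all blocks of all coefficients. Give the block $(i,j)$ of the coefficient of $t^k$ the weight $\chi_i-\chi_j-k\chi$. Then $\mathcal B=\mathcal B_-\oplus\mathcal B_+$, according as the weight is negative or not. Weights add under multiplication, so $\mathcal B_+$ is a finite dimensional unital algebra of polynomials, of degree at most some $k_0$. Every negative weight is at most $-c(k+1)$, for some $c>0$. If $\varepsilon<c/4$, the operators
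\[
V(t)\mapsto D_\xi V(\rho(\xi)t)D_\xi^{-1}
\]
therefore contract $\mathcal B_-$ uniformly.

Write $L_{T\xi}^{-1}A(\pi_\xi(t))L_\xi=D_\xi(I+E_\xi(t))$. As $A$ is rational, $\|E_\xi\|$ is at most $b(\xi)$ times a tempered function once $b$ is small enough. So for any given $\eta>0$ we may assume that $\|E_\xi\|\le\eta^2$. By the inverse function theorem, if $\eta$ is small and $V\in\mathcal B_-$ has norm at most $\eta$, there is a unique factorization
\[
(I+E_\xi)(I+V)=(I+V_-)(I+V_+)
\]
with small $V_\pm\in\mathcal B_\pm$. Moreover $\|V_-\|\le\eta+O(\eta^2)$, and $V\mapsto V_-$ has Lipschitz constant $1+O(\eta)$. So the maps $\Psi_\xi(V)=D_\xi V_-(\rho(\xi)t)D_\xi^{-1}$ are uniform contractions of the ball of radius $\eta$ in $\mathcal B_-$. The limit
\[
V_\xi=\lim_{n\to\infty}\Psi_{T^{-1}\xi}\circ\cdots\circ\Psi_{T^{-n}\xi}(0)
\]
satisfies $V_{T\xi}=\Psi_\xi(V_\xi)$. Put $H_\xi=L_\xi(I+V_\xi)$ and $\rho=\rho(\xi)$. With $V_+$ taken from the factorization for $V=V_\xi$, we get
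\[
A(\pi_\xi(\rho t))H_\xi(\rho t)=H_{T\xi}(t)Q_{\xi,1}(t),\qquad Q_{\xi,1}(t)=D_\xi(I+V_+(\rho t)).
\]
The matrices $Q_{\xi,1}^{\pm1}$ lie in $\mathcal B_+$ and are uniformly bounded. This gives (\ref{eq:Q}) for $n=1$. The general case follows by iteration, since $\mathcal B_+$ is an algebra stable under $t\mapsto\rho t$.
\end{proof}

Let $O\subset\pi_{T^n\xi}(\D)$ be an open set containing $x_{T^n\xi}$, and let $g$ be the branch of $\phi^{-n}$ on $O$ given by (i). Since $U$ is a component of $\phi^{-n}(U)$,
\begin{equation}\label{eq:access}
g\big(e_{T^n\xi}(O)\big)=e_\xi(g(O)).
\end{equation}
For $0<R\le1$ put $\Omega_\xi(R)=\pi_\xi^{-1}\big(e_\xi(\pi_\xi(R\D))\big)$. Then (\ref{eq:access}) gives $r\,\Omega_{T^n\xi}(R)=\Omega_\xi(|r|R)$, where $r=r_n(\xi)$.

\subsection{Independence at the boundary}

For Mahler functions, the next proposition is a form of Rand\'e's theorem on the natural boundary \cite{Ra}.

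\begin{prop}\label{prop:boundary}
Let $O$ be a connected open set meeting $\partial U$, and $\Omega$ a component of $O\cap U$. On $\Omega$, the coordinates of $Y$ are linearly independent over the meromorphic functions on $O$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:harm}(iv) and countability, there are a rational disc $D\subset O$, a component $\Omega_1\subset\Omega$ of $D\cap U$, and a set $E\subset\Xi$ of positive measure on which
\[
x_\xi\in D\subset\pi_\xi(\D),\qquad e_\xi(D)=\Omega_1.
\]
By Poincar\'e recurrence and Lemma \ref{lem:harm}(ii), we can find $\xi\in E$, with $x_\xi$ not periodic, and $n_j\to\infty$, such that $T^{-n_j}\xi\in E$ and $x_{T^{-n_j}\xi}\to x_\xi$. The corresponding branches $g_j$ of $\phi^{-n_j}$ on $D$ converge uniformly to the constant $x_\xi$. For large $j$ they map $D$ into a compact subset of $D$, and by (\ref{eq:access}) they map $\Omega_1$ into itself. Their fixed points tend to $x_\xi$ and differ from it, so two of them are distinct. Passing to iterates, we obtain two distinct branches $g,g'$ of the same $\phi^{-n}$ with these mapping properties.

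Let $\mathcal R$ be the space of meromorphic row vectors $c$ on $D$ with $cY=0$ on $\Omega_1$. Suppose that it has dimension $k>0$ over the meromorphic functions on $D$. If $c\in\mathcal R$ then $(cA_n^{-1})\circ g\in\mathcal R$, and this operation preserves linear independence. The same holds for $g'$. So the Pl\"ucker coordinates $v$ of $\mathcal R$, a holomorphic map from $D$ to a projective space, satisfy
\[
v\circ\phi^n=\Big(\bigwedge\nolimits^k{}^tA_n^{-1}\Big)v\quad\text{on }g(D)\cup g'(D).
\]
Apply Corollary \ref{cor:germ} to $\phi^n$, at the fixed point of $g$. The graph of $v$ embeds $D$ in $X(v)$, and $\Phi\circ g=\Phi\circ g'=\mathrm{id}$ on $D$. So $\Phi$ is not injective. The map $\phi^n$ is not Latt\`es, since it has an attracting fixed point. Hence $v$ is algebraic, and $\mathcal R$ contains a non-zero algebraic vector. This contradicts the freeness of $Y$.
\end{proof}

\subsection{Independence of translates}\label{subsec:translates}

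Apply the same constructions to $\psi$, $U'$ and $Z$. We mark the resulting objects by primes, denote points of $\Xi'$ by $\zeta$, and write $Z_\zeta$ for the normalized solution. We use common constants $\theta,C_0,k_0$. Put
\[
\mathcal S=\Xi\times\Xi'\times\{\sigma\in\C\mid C_0^{-1}\le|\sigma|\le1\}.
\]
For a polynomial row vector $p(t)$, let $\|p\|$ be its maximum on $|t|\le1/2$.

Call $q=(\xi,\zeta,\sigma)\in\mathcal S$ \emph{admissible} if there is a closed rational disc $B\subset\Omega_\xi(1/2)$ on which $Y_\xi(t)$ and $Z_\zeta(\sigma t)$ are defined and holomorphic. For $l\ge2$, call $q$ \emph{$(k,l)$-good} if $B$ can be chosen so that:
\begin{itemize}
\item $Y_\xi$ is bounded by $l$ on $B$, and $Z_\zeta$ is defined, holomorphic and bounded by $l$ at distance less than $3/l$ from $\sigma B$;
\item whenever $\deg p\le k$ and $|\sigma'-\sigma|+|s|\le1/l$,
\begin{equation}\label{eq:loj}
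\max_{t\in B}\big|p(t)\cdot\big(Y_\xi(t)\otimes Z_\zeta(\sigma't+s)\big)\big|\ge\big(|\sigma'-\sigma|+|s|\big)^l\,\|p\|.
\end{equation}
\end{itemize}
These are Borel conditions on $q$.

\begin{lem}\label{lem:good}
For every $k$, every admissible $q$ is $(k,l)$-good for some $l$.
\end{lem}

\begin{proof}
Evaluating the expression in (\ref{eq:loj}) at finitely many points of $B$ gives a linear map in $p$, which depends holomorphically on $(\sigma',s)$. Consider the maximal minors of all these maps. The ideal they generate in the local ring at $(\sigma,0)$ is generated by finitely many of them. If its zero set is contained in $\{(\sigma,0)\}$, then (\ref{eq:loj}) follows for large $l$ from the Nullstellensatz and Cramer's rule.

Otherwise all the minors vanish on an analytic curve through $(\sigma,0)$. Near a generic point of this curve, close to $(\sigma,0)$, we find an immersed disc $\tau\mapsto(\sigma(\tau),s(\tau))$ and a holomorphic family of polynomials $p(t,\tau)$, with $p(\cdot,0)\ne0$, such that
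\begin{equation}\label{eq:family}
\sum_{i,j}p_{ij}(t,\tau)\,Y_{\xi,i}(t)\,Z_{\zeta,j}(u)=0,\qquad u=u(t,\tau)=\sigma(\tau)t+s(\tau),
\end{equation}
for $t\in B$. We may assume that $u(\cdot,0)$ maps $\frac34\D$ into $\D$. The function $\partial_\tau u(t,0)$ vanishes for at most one $t$. Choose a path in $\frac34\D$ which avoids this value and joins $B$ to a point of $\pi_\xi^{-1}(\partial U)$. Let $t_1$ be its first point at which $\pi_\xi(t)\in\partial U$ or $\pi'_\zeta(u(t,0))\in\partial U'$. Identity (\ref{eq:family}) continues to a neighbourhood of $(t_2,0)$, for every earlier point $t_2$ of the path.

Near $(t_1,0)$ the functions $t$ and $u$ are coordinates, and the $p_{ij}$ are holomorphic on a bidisc in these coordinates. Take $t_2$ close to $t_1$. Suppose first that $\pi_\xi(t_1)\in\partial U$. Fix a generic $u$ near $u(t_2,0)$. Then (\ref{eq:family}) is a linear relation among the $Y_{\xi,i}$, whose coefficients are holomorphic in $t$ on a disc containing $t_1$ and $t_2$. By Proposition \ref{prop:boundary} they vanish. Thus, for all $i$,
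\[
\sum_jp_{ij}(t,\tau)\,Z_{\zeta,j}(u(t,\tau))=0\quad\text{near }(t_2,0).
\]
At $\tau=0$ these are relations among the $Z_{\zeta,j}$ whose coefficients are polynomials in $u$. Proposition \ref{prop:boundary}, applied to $Z$ and $O=\pi'_\zeta(\D)$, gives $p(\cdot,0)=0$, a contradiction. If instead $\pi'_\zeta(u(t_1,0))\in\partial U'$, the same argument applies with the roles of $t$ and $u$ exchanged.
\end{proof}

\section{Proof of the main theorems}

\subsection{Deduction of Theorem \ref{thm:B} from Theorem \ref{thm:C}}

\begin{lem}\label{lem:related}
If $\phi$ and $\psi$ fix $0$ and the diagonal satisfies (\ref{eq:preper}), then $\phi$ and $\psi$ are related.
\end{lem}

\begin{proof}
For $j\ge0$, the germs $(\phi^{n+ja},\psi^{m+jb})$ at $0$ parametrize branches of one algebraic curve at $(0,0)$. Two of these branches coincide. After renaming the exponents, there is a Puiseux series $h$, vanishing at $0$, with
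\[
\phi^{n+a}=\phi^n\circ h,\qquad\psi^{m+b}=\psi^m\circ h.
\]
If $\phi'(0)\ne0$ then $h=\phi^a$, and the second equation is the required relation. The case $\psi'(0)\ne0$ is symmetric.

Otherwise let $\beta$ and $\beta'$ be B\"ottcher coordinates for $\phi$ and $\psi$, and write $\beta\circ\phi^a=\beta^N$. The first equation shows that $\beta\circ h$ is $\beta^N$ times a root of unity. So $h$ is holomorphic of local degree $N$, and $\beta$ is a root of unity times a B\"ottcher coordinate for $h$. The same holds for $\beta'$. Hence $\beta'/\beta$ is a root of unity, and $\beta\circ\psi^b=\epsilon\beta^N$ for a root of unity $\epsilon$.

Put $\nu_j=1+N+\cdots+N^{j-1}$. Choose $i,j\ge1$ such that the order of $\epsilon$ divides $\nu_{i+j}-\nu_i=N^i\nu_j$. Then
\[
\beta\circ\phi^{ai}\circ\psi^{bj}=\epsilon^{N^i\nu_j}\beta^{N^{i+j}}=\beta\circ\phi^{a(i+j)},
\]
so the maps are related.
\end{proof}

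Let $Y$ and $Z$ be solutions of a $\phi$-system and a $\psi$-system, with coordinates in $F$. Any finite subset of $S_\phi$ or $S_\psi$ occurs among the coordinates of such a vector. It suffices to show that the $K^a$-spans of the coordinates of $Y$ and of $Z$ have bases whose products are linearly independent over $K^a$. Let $\phi_1$, $\varpi$ and $Y^1$ be given by Lemma \ref{lem:free}.

Suppose that $0$ is attracting for $\psi$, and let $\psi_1$, $\varpi'$ and $Z^1$ be given by the same lemma. Let $\Gamma$ be the irreducible algebraic curve containing the germ $(\varpi^{-1},\varpi'^{-1})$. If the products were dependent, Theorem \ref{thm:C} would give (\ref{eq:preper}) for $\Gamma$ and $(\phi_1,\psi_1)$. Applying $(\varpi,\varpi')$ gives (\ref{eq:preper}) for the diagonal and $(\phi,\psi)$. By Lemma \ref{lem:related} this contradicts the hypothesis.

Suppose that $0$ is repelling for $\psi$, with Poincar\'e function $P$. Choose a $K^a$-basis $Z_j$ among the coordinates of $Z$. Assume that $\sum c_{ij}Y^1_i(x)Z_j=0$, where $x=\varpi^{-1}(z)$ and $c_{ij}\in K^a$. Substitute $z=P(u)$. Then $x$, the $c_{ij}$ and the $Z_j$ all become meromorphic on a connected finite branched cover $W$ of the $u$-plane. Let $U_1$ be the immediate basin of $\phi_1$, and $W_0$ the component of $x^{-1}(U_1)$ containing the base point. The relation holds on $W_0$.

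Since $P$ omits at most two values, $x$ maps uncountably many points of $W$ to the Julia set of $\phi_1$. So $\partial W_0$ is not discrete, and it contains a point at which $x$ is a local coordinate. Proposition \ref{prop:boundary}, applied at this point, gives $\sum_jc_{ij}Z_j=0$ for all $i$. Hence all the $c_{ij}$ vanish. This proves Theorem \ref{thm:B}.

\subsection{Proof of Theorem \ref{thm:A}}

\subsubsection{The exceptional pairs}

Clearly (ii) implies (i). We show that (iii) implies (ii). If $0$ is repelling, the germ $s=P^{-1}$ is a transcendental element of $S_\phi$. If moreover $\psi$ commutes with $\phi$, then $\psi$ is also linear in $s$, so $s\in S_\psi$.

If $0$ is attracting, choose a finite $b\ne0$ in the immediate basin and put
\[
f=\sum_{n\ge0}\frac{\phi^n}{\phi^n-b}.
\]
Then $f-f\circ\phi\in K$, so $f\in S_\phi$. It has a pole at each of the infinitely many iterated preimages of $b$ in the immediate basin, so it is transcendental.

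Thus $S_\phi$ always contains a transcendental element. If $\phi^a\circ\psi^b=\phi^c$ and $Y$ solves (\ref{eq:system}), then $Y\circ\psi^b=(A_a\circ\psi^b)^{-1}A_cY$. Hence $(Y,Y\circ\psi,\dots,Y\circ\psi^{b-1})$ solves a $\psi$-system, and $S_\phi\subset S_\psi$.

\subsubsection{The repelling case}

Assume (i). If $0$ is attracting for one of the maps, Theorem \ref{thm:B} shows that they are related. So let $0$ be repelling for both. Write $z=P_1(s)=P_2(u)$ for the two Poincar\'e functions, and put $\mu=\psi'(0)$. We must show that the maps commute.

Let $X_1=X(f)$ and $X_2=X(g)$. They are not compact, and $P_i=z\circ h_i$ for maps $h_i:\C\to X_i$. So each $X_i$ is $\C$ or $\C^\times$; let $x_i$ be its coordinate.

The function $z$ is transcendental on $X_1$. Otherwise $f$ would have boundedly many branches over every point, and so would $v=(1:f:f\circ\phi:\cdots:f\circ\phi^{n-1})$, where $n$ is the order of an equation for $f$. Corollary \ref{cor:germ} would then show that $v$ is algebraic. The same holds on $X_2$. Proposition \ref{prop:factor} therefore applies to $h_1$ and $h_2$.

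Since $f$ is algebraic over $K(g)$ and $g$ is algebraic over $K(f)$, the surface $X(f,g)$ is a finite branched cover of both $X_1$ and $X_2$. Its image in $X_1\times X_2$ is an analytic curve, proper over both factors. Taking the closure in $\PP^1\times\PP^1$ adds only points both of whose coordinates are punctures. By the theorems of Remmert--Stein and Chow the curve is algebraic. Thus the germs $x_1=h_1(s)$ and $x_2=h_2(u)$ are algebraically dependent.

\emph{Suppose that $h_1$ and $h_2$ are polynomials.} Then the germ $(s,u)$ lies on an irreducible algebraic curve $C$, and $P_1(s)=P_2(u)$ on all of $C$. Take a place of $C$ at which $s=\infty$. There $u=\infty$ as well, since $P_1$ is transcendental. So $\kappa^{-1}\log u$, as a function of $\ell=\log s$, belongs to $\mathcal G$ for some rational $\kappa>0$. Define $M\in\mathcal G$ by $(\log u)\circ M=\log u+\log\mu$. Then $P_1\circ M=\psi\circ P_1$, so $M\in\mathcal G_{P_1}$.

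If $M$ commutes with $L$, it is a translation in $\ell$. If not, their commutator is a non-trivial parabolic element, and Lemma \ref{lem:sym} applies. In both cases $M$ is affine in $s^\eta$ for some rational $\eta>0$, with multiplier of modulus $|\mu|^{\eta/\kappa}\ne1$. For a suitable constant $c$, the function $s^\eta+c$ is then an eigenfunction of $M$. Its Puiseux expansion in $1/u$ must be a monomial:
\[
s^\eta+c=c'u^{\eta/\kappa}.
\]
Continue this identity along $C$ to the original germ. There $s$ and $u$ tend to $0$ and $s/u$ tends to $1$. We get $c=0$, then $\kappa=1$, and finally $s=u$. So both maps are linear in $s$, and they commute.

\emph{Suppose that $h_1$ is as in Proposition \ref{prop:factor}(b)}, and put $w=s^{1/k}$. Then $dw/dz$ is algebraic over $\C(z)$, and $dw/dx_1$ is algebraic over $\C(x_1)$. Since $z$ is transcendental over $\C(x_1)$, a function algebraic over both fields is constant.

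If $h_2$ is a polynomial, then $dw/du$ is algebraic over $\C(u)$. The ratio $d(w\circ\psi)/dw$ is then algebraic over both $\C(z)$ and $\C(x_1)$, and so is constant. If $h_2$ is as in (b), with variable $w'$, then $dw/dw'$ is constant for the same reason. As $\psi$ is linear in $w'$, the ratio $d(w\circ\psi)/dw$ is again constant. In both cases $w\circ\psi$ is a constant multiple of $w$, because both vanish at $z=0$. So $\psi$ is linear in $s$, and commutes with $\phi$. The remaining case is symmetric. This proves Theorem \ref{thm:A}.

\subsection{Proof of Theorem \ref{thm:C}: magnifying a relation}

We use the notation of Section 4. A \emph{relation of radius $R\le1$} at $(\xi,\zeta)$ consists of a non-constant holomorphic map $\gamma:R\D\to\D$ and a bounded holomorphic row vector $c\not\equiv0$ on $R\D$, such that
\[
\pi'_\zeta(\gamma(t))\in U',\qquad c(t)\cdot\big(Y_\xi(t)\otimes Z_\zeta(\gamma(t))\big)=0\qquad\text{for }t\in\Omega_\xi(R).
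\]
Its \emph{curve} is the image of $(\pi_\xi,\pi'_\zeta\circ\gamma)$.

\begin{lem}\label{lem:zoom}
Given $R$ and $M\ge1$, there is an integer $k$ with the following property. Let $(\gamma,c)$ be a relation of radius $R$ at $(\xi,\zeta)$, with $|c|\le1$. Put
\[
r=r_n(\xi),\quad r'=r'_m(\zeta),\quad s=\gamma(0)/r',\quad\sigma=\gamma'(0)r/r'.
\]
Assume that $|r|$ is small enough in terms of $R$ and $M$, and that
\[
M^{-1}\le|r/r'|\le M,\qquad\max_{|t|\le|r|/2}|c(t)|\ge|r|^M,\qquad|s|+|\sigma|/2\le3/4.
\]
Then there is a relation $(\widetilde\gamma,\widetilde c)$ of radius $1/2$ at $(T^n\xi,T'^m\zeta)$, whose curve lies in the image of the curve of $(\gamma,c)$ under $(\phi^n,\psi^m)$, such that
\[
\widetilde\gamma(t)=\sigma t+s+O(r),\qquad\widetilde c(t)=p(t)+O(r),\qquad\deg p\le k,\quad\|p\|=1.
\]
The implied constants do not depend on the relation, nor on $\xi,\zeta,n,m$.
\end{lem}

\begin{proof}
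Put $\widetilde\gamma(t)=\gamma(rt)/r'$. Its expansion follows from Cauchy's estimates, and it maps $\frac12\D$ into $\D$. Put
\[
\widetilde c(t)=c(rt)\big(Q_{\xi,n}(t)^{-1}\otimes Q'_{\zeta,m}(\widetilde\gamma(t))^{-1}\big).
\]
By (\ref{eq:Q}) and (\ref{eq:access}), this pair is a relation of radius $1/2$.

The matrices $Q^{\pm1}$ and $Q'^{\pm1}$ are polynomials of bounded degree, and $C_0^n$ and $C_0^m$ are bounded by a fixed power of $|r|^{-1}$. So there is a constant $C_1$ such that $\widetilde c$ is holomorphic and bounded by $|r|^{-C_1}$ on the large disc $|t|<R/|r|$, while its maximum on $|t|\le1/2$ is at least $|r|^{M+C_1}$. Take $k\ge M+2C_1$. By Cauchy's estimates, the Taylor polynomial of degree $k$ approximates $\widetilde c$ on $|t|\le1/2$ with relative error $O(r)$. It remains to multiply $\widetilde c$ by a scalar.
\end{proof}

We shall take limits in $\Xi$ and $\Xi'$. A standard Borel space has a Polish topology, with the same Borel sets, for which a given Borel self-map and countably many given Borel maps to Polish spaces are continuous \cite[\S13]{Ke}. Choose one on $\Xi$ such that $T$, $\rho$, $\xi\mapsto\pi_\xi$ and $\xi\mapsto H_\xi$ are continuous, the last two for locally uniform convergence. We also require the sets $\{\xi\mid x_\xi\in D,\ e_\xi(D)=\Omega\}$ to be open, for all rational discs $D$ and all components $\Omega$ of $D\cap U$. Do the same on $\Xi'$. By the ergodic theorem, almost every point is \emph{generic}: the empirical measures of its forward orbit converge weakly to the invariant measure.

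We now produce a first relation. Let $\widetilde\Gamma$ be a compact Riemann surface covering $\Gamma$, on which the coefficients $c_{ij}$ of the given dependence are meromorphic. The identity $\sum c_{ij}Y_i(x)Z_j(y)=0$ holds on a component $\Omega_0$ of $x^{-1}(U)\cap y^{-1}(U')$. Let $E\subset\widetilde\Gamma$ be the finite set of critical points of $x$ and $y$ and poles of the $c_{ij}$.

Every point of $\partial\Omega_0\setminus E$ has $x\in\partial U$ \emph{and} $y\in\partial U'$. Indeed, suppose for example that $x\in\partial U$ and $y\in U'$ there. Then the $Z_j(y)$ are meromorphic near that point, and Proposition \ref{prop:boundary} gives $\sum_jc_{ij}Z_j(y)=0$ for all $i$. This contradicts the freeness of $Z$.

Run Brownian motion in $\Omega_0$ until it exits, almost surely at a point outside $E$. Its images under $x$ and $y$ are, up to time change, Brownian paths stopped on leaving $U$ and $U'$. By Lemma \ref{lem:harm}(i), we can choose the path so that the two accesses lift to generic points $\xi_0\in\Xi$ and $\zeta_0\in\Xi'$. Near the exit point, $x$ and $y$ are coordinates on $\widetilde\Gamma$. For a small disc $D\ni x_{\xi_0}$, the local lift of $e_{\xi_0}(D)$ meets $\Omega_0$ and avoids $\partial\Omega_0$, so it lies in $\Omega_0$. We thus obtain a relation $(\gamma_0,c_0)$ at $(\xi_0,\zeta_0)$, with curve in $\Gamma$, such that $\gamma_0(0)=0$, $\gamma_0'(0)\ne0$ and $|c_0|\le1$.

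For large $n$, let $m_n$ be the largest $m$ such that $|\gamma_0'(0)r_n(\xi_0)/r'_m(\zeta_0)|\le1$, and put
\[
q_n^*=\Big(T^n\xi_0,\ T'^{m_n}\zeta_0,\ \gamma_0'(0)\frac{r_n(\xi_0)}{r'_{m_n}(\zeta_0)}\Big)\in\mathcal S,\qquad\Gamma_n=(\phi^n,\psi^{m_n})(\Gamma).
\]
The sequence $m_n$ is non-decreasing, its increments are bounded by some $j_0$, and it takes each value a bounded number of times.

\begin{lem}\label{lem:transfer}
Suppose that $n_i\to\infty$ and $q^*_{n_i}\to q=(\xi,\zeta,\sigma)$. After passing to a subsequence, there are $R>0$ and relations $(\gamma_i,c_i)$ of radius $R$ at $(\xi,\zeta)$, with curves in $\Gamma_{n_i}$ and $|c_i|\le1$, such that $\gamma_i(t)\to\sigma t$ and $c_i\to c_\infty\not\equiv0$ uniformly. Moreover $q$ is admissible.
\end{lem}

\begin{proof}
Write $q^*_{n_i}=(\xi_i,\zeta_i,\sigma_i)$. Apply Lemma \ref{lem:zoom} to $(\gamma_0,c_0)$, with $M$ large. It gives relations of radius $1/2$ at $(\xi_i,\zeta_i)$, with curves in $\Gamma_{n_i}$. Along a subsequence they converge to a pair consisting of $\sigma t$ and a non-zero polynomial vector.

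We rewrite them in the charts at $(\xi,\zeta)$. The changes of coordinate $\pi_{\xi_i}^{-1}\circ\pi_\xi$ and $\pi'^{-1}_\zeta\circ\pi'_{\zeta_i}$ tend to the identity, and so do the changes of basis coming from $H$ and $H'$. To check the domains, choose a rational disc $D$ and a number $R$ with
\[
\pi_\xi(R\D)\subset D\subset\pi_\xi(\tfrac14\D).
\]
For large $i$ we have $D\subset\pi_{\xi_i}(\frac12\D)$ and $e_{\xi_i}(D)=e_\xi(D)$. Hence $\pi_\xi(\Omega_\xi(R))\subset\pi_{\xi_i}(\Omega_{\xi_i}(1/2))$. After multiplying by a fixed scalar we get the required relations.

By Hurwitz's theorem, every point of $\sigma\Omega_\xi(R)$ lies in $\gamma_i(\Omega_\xi(R))$ for large $i$. So $Z_\zeta(\sigma t)$ is defined on $\Omega_\xi(R)$, and $q$ is admissible.
\end{proof}

\subsection{Conclusion of the proof: the curves repeat}

A \emph{chain} is a sequence $(q_n)_{n\ge0}$ in $\mathcal S$ in which every term $(\xi,\zeta,\sigma)$ is followed by
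\[
\big(T\xi,\ T'^j\zeta,\ \sigma\rho(\xi)/r'_j(\zeta)\big)\qquad\text{for some }0\le j\le j_0.
\]
The chains form a closed, shift-invariant subset of $\mathcal S^{\mathbb N}$, and the tails of $(q_n^*)$ are chains. The empirical measures of these tails form a tight family, because $\xi_0$ and $\zeta_0$ are generic and because of the properties of $m_n$. Let $\nu$ be a weak limit point. It is a shift-invariant probability measure on chains. Its marginal $\nu_0$ on $\mathcal S$ projects to $\widehat\omega$ on $\Xi$.

Every point of the support of $\nu_0$ is a limit of points $q^*_{n_i}$ with $n_i\to\infty$, so it is admissible. By Lemma \ref{lem:good} and the ergodic theorem, $\nu$-almost every chain has the following property:
\begin{itemize}
\item[$(*)$] For every $k$ there is an $l$ such that the set of $n$ for which $q_n$ is $(k,l)$-good has a density, and this density is positive.
\end{itemize}

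\begin{claim}\label{claim}
Let $(q_n)$ be a chain satisfying $(*)$, with $q_0=(\xi,\zeta,\sigma)$. There is a neighbourhood $W$ of $q_0$ such that $(x_\xi,x'_\zeta)\in\Gamma_n$ for all large $n$ with $q_n^*\in W$.
\end{claim}

\begin{proof}
If not, there are $n_i\to\infty$ with $q^*_{n_i}\to q_0$ and $(x_\xi,x'_\zeta)\notin\Gamma_{n_i}$. Take $(\gamma_i,c_i)$ as in Lemma \ref{lem:transfer}. Then $\delta_i=|\gamma_i(0)|$ is non-zero and tends to $0$.

Some Taylor coefficient of $c_\infty$ is non-zero. So there is an $M\ge C_0$ such that $\max_{|t|\le|r|/2}|c_i|\ge|r|^M$ for all large $i$ and all small $r$. Let $k$ be given by Lemma \ref{lem:zoom}, and then $l$ by $(*)$. Call $n$ good if $q_n$ is $(k,l)$-good.

The ratio of consecutive good indices tends to $1$, since they have positive density. The same is true of the ratio of the corresponding numbers $\log|r_n(\xi)|$, because $\log|\rho|$ lies between two negative constants. For large $i$ we can therefore choose a good $n$ such that $r=r_n(\xi)$ satisfies
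\[
\delta_i^{\,1-1/(3l)}\le|r|\le\delta_i^{\,1-1/(2l)}.
\]
Write $q_n=(T^n\xi,T'^m\zeta,\sigma_n)$, where $\sigma_n=\sigma r/r'$ and $r'=r'_m(\zeta)$. Then $C_0^{-1}\le|r/r'|\le C_0$. Put $s=\gamma_i(0)/r'$ and $\sigma'=\gamma_i'(0)r/r'$. As $i\to\infty$, both $s$ and $\sigma'-\sigma_n$ tend to $0$, while
\[
|s|\ge C_0^{-1}\delta_i^{\,1/(2l)}.
\]

Lemma \ref{lem:zoom} gives a relation at $(T^n\xi,T'^m\zeta)$ which is within $O(r)$ of a pair $(\sigma't+s,\,p)$, with $\deg p\le k$ and $\|p\|=1$. It holds on the disc $B$ attached to the good point $q_n$. On $B$ and near $\sigma_nB$, the two solutions and the derivative of $Z_{T'^m\zeta}$ are bounded in terms of $l$. Hence
\[
\max_{t\in B}\big|p(t)\cdot\big(Y_{T^n\xi}(t)\otimes Z_{T'^m\zeta}(\sigma't+s)\big)\big|=O(r)=O(\delta_i^{3/4}).
\]
By (\ref{eq:loj}), the left side is at least $|s|^l\ge C_0^{-l}\delta_i^{1/2}$. This is impossible for large $i$.
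\end{proof}

The conclusion of Claim \ref{claim} holds for $\nu_0$-almost every $q_0$, and $\mathcal S$ has a countable base. So there are an open set $W$, an integer $n_0$, and a subset $W_1\subset W$ of positive $\nu_0$-measure, such that
\[
(x_\xi,x'_\zeta)\in\Gamma_n\qquad\text{whenever }(\xi,\zeta,\sigma)\in W_1,\ n\ge n_0\text{ and }q_n^*\in W.
\]
Since $\nu_0(W)>0$, we have $q_n^*\in W$ for infinitely many $n$. Since the law of $x_\xi$ has no atoms, the points $(x_\xi,x'_\zeta)$ coming from $W_1$ form an infinite set. The irreducible algebraic curves $\Gamma_n$ with $n\ge n_0$ and $q_n^*\in W$ all contain this set, so they coincide. Choosing two such indices $n<n'$ with $1\le m_n<m_{n'}$ gives (\ref{eq:preper}). This proves Theorem \ref{thm:C}, and with it Theorems \ref{thm:A} and \ref{thm:B}. \qed

\end{document}
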